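\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered,noend]{algorithm2e}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\tilde O}
\newcommand{\TL}{T_{\mathrm{Laplacian}}(G)}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\xm}{x^{\mathrm{mid}}}
\newcommand{\Fr}{\mathrm F}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\out}{out}

\begin{document}

\title{Minimum Cost Flow in a Sublinear Number of CONGEST Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
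\maketitle

\begin{abstract}
We study exact minimum cost flow in CONGEST networks with $n$ nodes, diameter $D$, and polynomially bounded integer costs and capacities. We give a randomized algorithm that takes $n^{o(1)}(n^{3/4}+\sqrt{nD})$ rounds, which is sublinear whenever $D\le n^{1-\Omega(1)}$. The best earlier bound was $n^{1/2+o(1)}(\sqrt n+D)$~\cite{dV23}. More generally, if a Laplacian system on the network can be solved in $T$ rounds, we need $n^{1/2+o(1)}\sqrt T$ rounds in place of $\Ot(\sqrt n\,T)$. The algorithm is an interior point method that runs on a hierarchy of clusters of the network. Its weights make the interaction between clusters change slowly, so that only one in every $\sqrt T$ iterations needs global communication.
\end{abstract}

\section{Introduction}

In the CONGEST model~\cite{Pel00}, the network is a connected graph $G$ with $n$ nodes and hop diameter $D$. In each round, $O(\log n)$ bits can cross each link in each direction. In a flow problem the arcs lie on the links, $O(1)$ per link. The endpoints of an arc know its cost and capacity, and must learn its flow. Minimum cost flow requires $\tilde\Omega(\sqrt n+D)$ rounds~\cite{SHK12}. For general capacities no algorithm with $o(n)$ rounds was known, even when $D=O(\log n)$.

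The fastest known algorithms are interior point methods, which solve Laplacian systems in every iteration. Forster, Goranci, Liu, Peng, Sun, and Ye~\cite{FGL21} solve such a system in $n^{o(1)}(\sqrt n+D)$ rounds. De Vos~\cite{dV23} combined their solver with the $\Ot(\sqrt n)$-iteration method of Lee and Sidford~\cite{LS14}, and obtained the product of the two bounds. The first factor is almost optimal, and lowering the second is a major open problem. We show that one does not have to pay their product.

\subsection{Our Results}

Let $\TL\ge D$ be a known bound on the number of rounds needed to solve a Laplacian system on $G$, with polynomially bounded weights, up to error $1/\poly(n)$. All our algorithms succeed with high probability.

\begin{theorem}\label{thm:flow}
In a directed graph with positive integer costs and capacities at most $M\ge2$, an exact minimum cost maximum $s$-$t$ flow can be computed in
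\[ n^{1/2+o(1)}\sqrt{\TL}\,\log^3M \]
rounds of the CONGEST model.
\end{theorem}

The main theorem of~\cite{dV23} has $\TL$ in place of its square root. Inserting the solvers of~\cite{FGL21,ALH22} gives the following bounds.

\begin{corollary}\label{cor:main}
For polynomially bounded inputs, minimum cost flow, maximum flow, and maximum weight bipartite matching take $n^{o(1)}(n^{3/4}+\sqrt{nD})$ rounds on every network. On planar and excluded-minor networks, the two flow problems take $n^{1/2+o(1)}\sqrt D$ rounds.
\end{corollary}

In particular, $n^{1+o(1)}$ rounds suffice for every diameter, where the earlier bound could be as large as $n^{3/2+o(1)}$. Both statements follow from the next theorem by standard reductions, which we give in Appendix~\ref{app:flow}.

\begin{theorem}\label{thm:circ}
For polynomially bounded integer capacities and integer costs of either sign, an integral minimum cost circulation can be computed in $n^{1/2+o(1)}\sqrt{\TL}$ rounds.
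\end{theorem}

We do not reach the lower bound $\tilde\Omega(\sqrt n+D)$. The gap shrinks from $n^{1/2+o(1)}$ to at most $n^{1/4+o(1)}$. Closing it for all $D$ is, to our knowledge, open even for directed shortest paths.

\subsection{Related Work}

\paragraph{Distributed Flow Algorithms}
The bound of~\cite{dV23} is the best we know of for general networks, also for maximum flow; see the recent overview in~\cite{Sen26}. For unit capacities, \cite{FGL21} gives $m^{3/7+o(1)}(\sqrt nD^{1/4}+D)$ rounds on $m$ edges. Corollary~\ref{cor:main} improves on both bounds for all $m$ and $D$. Maximum cardinality bipartite matching takes $O(n\log n)$ rounds by~\cite{AKO18}. Faster algorithms are known for approximate undirected maximum flow~\cite{GKK18} and for shortest paths with negative weights~\cite{ABC24}. Maximum flow in planar networks has dedicated algorithms~\cite{ADPW25,Sen26}, which we do not claim to improve.

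\paragraph{Interior Point Methods}
Weighting the central path by leverage scores, and following the weights from noisy estimates, are ideas of Lee and Sidford~\cite{LS14}. So is the joint use of a weighted $\ell_2$ bound and a coordinate-wise bound. We use a primal-dual method with damped leverage scores, in the spirit of~\cite{BLSS20,BLL21}. The tolerance of coordinate-wise errors and the use of several time scales come from Cohen, Lee, and Song~\cite{CLS19}. Dong et al.~\cite{DGG22} run an interior point method on a separator hierarchy to reduce sequential time. In our method the hierarchy also determines the central path. The scores we use measure the influence of an edge on a Schur complement, a quantity that appears in~\cite{LS18,FGL21} for sparsification.

\paragraph{Expander Hierarchies}
Our clusters form a variant of the boundary-linked expander hierarchy of Goranci, R\"acke, Saranurak, and Tan~\cite{GRST21}; see also~\cite{LRW25}. We build it from distributed expander decomposition and routing~\cite{GKS17,GL18,CS20}, trimming~\cite{SW19}, and the cut-matching game~\cite{KRV09}.

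\section{Overview and Techniques}

\subsection{Clusters}
For every $h\le\TL$, we split the links into clusters that have about $n/h$ boundary nodes in total, and in which Laplacian systems take about $h$ rounds. In fact $h$ systems can be solved together in that time.

The clusters interact only through their boundary nodes. One may therefore hope that they need to be coordinated only $\sqrt{n/h}$ times, that is, once in $\sqrt h$ iterations. If slightly larger clusters do the coordination, it costs about $\sqrt{n/h}\cdot h=\sqrt{nh}$ rounds in total. At $h=\TL$ we switch to the global solver. This gives the bound of Theorem~\ref{thm:circ}.

\subsection{Interior Point Method}
On the usual central path, one edge can change the behavior of its cluster in a constant number of iterations. We prevent this by adding to the weight of each edge $h$ times its influence on the boundary of its cluster. The total weight remains $\Ot(n)$. Three facts then make the method work.

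First, the weights move no faster than the conductances (Lemma~\ref{lm:sens}). After a slight damping, this lets us follow them. Second, they can be followed by a fixed rule that each edge applies by itself (Lemma~\ref{lm:centered}). This matters, since normalizing each step globally would cost $\sqrt nD$ rounds. Third, both the weights and the Newton step can be recovered from old solves in large clusters and recent solves in small ones (Lemmas~\ref{lm:scores} and~\ref{lm:newton}).

\section{A Multilevel Interior Point Method}\label{sc:ipm}

This section proves Theorem~\ref{thm:circ}. Write $T=\TL$. By~\cite{FGL21} we may assume $T\le n^{1+o(1)}$. Fix an integer $k\ge2$, put $\beta=\lceil n^{1/k}\rceil$, and let $L\ge1$ be the least integer with $\beta^{2L}\ge T$. Thus $L=O(k)$.

We prove a bound of $\sqrt{nT}\beta^{O(1)}$ rounds for large $n$. Exponents in $\beta^{O(1)}$ are always absolute constants, so the theorem follows by letting $k$ grow slowly. All other hidden constants, including the powers of $\log n$ in $\Ot(\cdot)$, may depend on $k$ and on the polynomial that bounds the input. Scalar operations on vectors act on each coordinate.

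\paragraph{Definitions and Set-Up}
The instance has $m$ arcs, capacities $u\ge1$, and costs $q$. By Lemma~\ref{lm:prep} we may assume that every link carries an arc, that $u/2$ is a circulation, and that it suffices to come within $1/3$ of the optimal cost.

Subdivide each arc $e$ by a midpoint. Direct both halves towards the midpoint, $e^+$ from the tail and $e^-$ from the head. For a half $a$, let $\bar a$ be the other half. A flow $f$ corresponds to $x_{e^+}=f_e$ and $x_{e^-}=u_e-f_e$, and we set $q_{e^+}=q_e$ and $q_{e^-}=0$. Let $\cN$ be the space of circulations of the subdivided graph, and $\cQ=\cN^\perp$ the space of potential differences. With $\xm_{e^\pm}=u_e/2$, the problem is
\[ \min\{q^Tx : x\in\xm+\cN,\ x\ge0\}. \]
If $x$ is feasible, $x^*$ is optimal, and $0\le s\in\theta q+\cQ$, then
\begin{equation}\label{eq:gap}
\theta\, q^T(x-x^*)=s^T(x-x^*)\le s^Tx .
\end{equation}

\begin{definition}
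A \emph{hierarchy} consists of partitions of the links into \emph{clusters}, one for each level $j=0,\dots,L-1$, each refining the next. A node belongs to a cluster if it is incident to one of its links. A \emph{port} of level $0$ is a pair $(v,S)$ where $v$ belongs to the level-$0$ cluster $S$. A port of level $j\ge1$ is a pair $(v,S)$ where $v$ belongs to the level-$j$ cluster $S$ and to another cluster of that level.
\end{definition}

A \emph{level-$j$ solve} solves one Laplacian system in every level-$j$ cluster, either without boundary conditions or with the potentials of the ports fixed to zero. Section~\ref{sc:hierarchy} proves the following.

\begin{lemma}\label{lm:hierarchy}
In $\sqrt n\,\beta^{L+O(1)}$ rounds we can compute a hierarchy in which level $j$ has $\Ot(n/\beta^{2j})$ ports, and any batch of $\beta^{2j}$ level-$j$ solves takes $\beta^{2j+O(1)}$ rounds.
\end{lemma}

Let $\cN_j\subseteq\cN$ be spanned by the circulations inside single level-$j$ clusters. Let $\cQ_j\subseteq\cQ$ come from the potentials that vanish on all nodes with a level-$j$ port. Both spaces grow with $j$, and $\cQ_0$ consists of the vectors that agree on the two halves of every arc.

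For conductances $c>0$ on the halves, write $C=\diag(c)$. Let $N_j$ and $Q_j$ be the orthogonal projections onto the mutually orthogonal spaces $C^{-1/2}\cN_j$ and $C^{1/2}\cQ_j$. Put
\[ R_j=I-N_j-Q_j,\qquad \tau^j_a=(R_j)_{aa}. \]
The $R_j$ are projections with decreasing ranges. The space $\cN_j^\perp$ consists of the potential differences on the disjoint union of the clusters. Hence the rank of $R_j$ is at most the number of ports. Applying $I-N_j$ or $Q_j$ to a vector is a level-$j$ solve, once the endpoints of each arc have eliminated its midpoint.

\paragraph{The Weight Function}
Let $\alpha=1/\log^3n$, and define $g=g(c)$ by
\[ g_a=\frac nm+\sum_{j<L}\beta^{2j}\big((1-\alpha)\tau^j_a+\alpha\tau^j_{\bar a}\big). \]
Write $g(e)=g_{e^+}+g_{e^-}$, and likewise $\tau^0(e)$. Then
\begin{equation}\label{eq:g}
\sum_ag_a=\Ot(n),\qquad \sum_j\beta^{2j}\tau^j_a\le\frac{g_a}{1-\alpha},\qquad g_{e^\pm}\ge\alpha g(e),\qquad g(e)\ge\tau^0(e).
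\end{equation}
We use one \emph{global norm}, and one \emph{local norm} for each arc $e$:
\[ \|y\|_g^2=\sum_ag_ay_a^2,\qquad \|y\|_e^2=\frac{g_{e^+}y_{e^+}^2+g_{e^-}y_{e^-}^2}{g(e)}. \]
The phrase ``every norm'' refers to these $m+1$ (semi)norms. By~\eqref{eq:g}, $\|y\|_\infty\le\alpha^{-1/2}\max_e\|y\|_e$.

In the next two lemmas $c$ moves along a differentiable path, $z=\frac d{dt}\log c$, and $Z=\diag(z)$.

\begin{lemma}\label{lm:deriv}
\begin{enumerate}[(a)]
\item Let $y$ be fixed, and let $v=(I-Q_j)C^{1/2}y$ or $v=(I-N_j)C^{-1/2}y$. Then $\|\dot v\|_2=\frac12\|Zv\|_2$.
\item We have $\dot R_j=\frac12(X_j+X_j^T)$, where $X_j=(N_j-Q_j)ZR_j$. Moreover $\|X_j\|_\Fr^2\le\|ZR_j\|_\Fr^2=\sum_a\tau^j_az_a^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ project onto the column space of $C^{\pm1/2}B$, for a fixed matrix $B$ of full column rank. Differentiating $\Pi=C^{\pm1/2}B(B^TC^{\pm1}B)^{-1}B^TC^{\pm1/2}$ gives
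\[ \dot\Pi=\pm\tfrac12\big((I-\Pi)Z\Pi+\Pi Z(I-\Pi)\big). \]
For $v=(I-\Pi)C^{\pm1/2}y$ we get $\dot v=\pm\frac12(I-2\Pi)Zv$, and $I-2\Pi$ is orthogonal. For (b), insert the formula into $\dot R_j=-\dot N_j-\dot Q_j$. The terms $N_jZQ_j$ and $Q_jZN_j$ cancel. Finally, $N_j-Q_j$ has operator norm at most $1$.
\end{proof}

\begin{lemma}\label{lm:sens}
The vector $\ell=\frac d{dt}\log g$ satisfies
\[ \|\ell\|_g\le(1-\alpha)^{-1/2}\|z\|_g,\qquad \|\ell\|_e\le(1-\alpha)^{-1/2}\|z\|_e+3\|z\|_g . \]
\end{lemma}
\begin{proof}
Write $X[a]$ for a row of a matrix $X$, and $X[e]$ for the two rows of $e$. Since $X_j=X_jR_j$, we have $|\dot\tau^j_a|=|(X_j)_{aa}|\le(\tau^j_a)^{1/2}\|X_j[a]\|_2$. By Cauchy--Schwarz,
\[ \dot g_a^2\le g_a\sum_j\beta^{2j}\big((1-\alpha)\|X_j[a]\|_2^2+\alpha\|X_j[\bar a]\|_2^2\big). \]
Hence $g(e)\|\ell\|_e^2\le\sum_j\beta^{2j}\|X_j[e]\|_\Fr^2$. Summing over $e$ and using Lemma~\ref{lm:deriv}(b) and~\eqref{eq:g} gives the first bound.

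For the second, write $N_j-Q_j=(I-2Q_0)-Y$ with $Y=2(Q_j-Q_0)+R_j$. The matrix $I-2Q_0$ is orthogonal and block diagonal, with one block per arc. The matrix $Y$ has operator norm at most $2$, and $Y=R_0Y$. Therefore
\[ \|X_j[e]\|_\Fr\le\|(ZR_j)[e]\|_\Fr+2\sqrt{\tau^0(e)}\,\|ZR_j\|_\Fr . \]
Multiply by $\beta^j$, take the $\ell_2$ norm over $j$, and apply~\eqref{eq:g}.
\end{proof}

\paragraph{Staying Centered}
A \emph{state} is a pair of vectors $x,s>0$. It determines
\[ w=xs,\qquad c=(x/s)^{1-\alpha},\qquad g=g(c),\qquad \gamma=\log(w/g). \]
We call it \emph{bounded} if all entries of $x$ and $s$ lie between $1/\poly(n)$ and $\poly(n)$. Our aim is to keep the error $\gamma$ small.

Let $\rho=\beta^{-5}$ and $\eta=\beta^{-6}/\sqrt n$. The constant vector $\eta$ has size at most $\rho$ in every norm. Let $K=O(k)$ be the least integer with $\eta\beta^K\ge\beta^{-4}$. A coordinate with error $y$ will be corrected at the speed
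\[ \psi(y)=\sum_{i=0}^K\psi_i(y),\qquad \psi_i(y)=\eta\beta^i\sign(y)\max\{\beta|y|-i,0\}. \]
If $\psi_i$ is the last nonzero term at $y$, then $\psi'(y)\le2\eta\beta^{i+1}$, and $|\psi(y)|\ge\eta\beta^{i-1}$ unless $i=0$. So $\psi'\le2\beta^2(|\psi|+\eta)$ almost everywhere. As all $\psi_i$ are nondecreasing, it follows that
\begin{equation}\label{eq:lip}
\sum_i|\psi_i(y')-\psi_i(y)|=O(1/\beta)\,(|\psi(y)|+\eta)\qquad\text{if }|y'-y|\le\beta^{-3}.
\end{equation}

\begin{definition}\label{def:step}
Let $\|\hat\gamma-\gamma\|_\infty\le\beta^{-3}$ and $\xi=-\sqrt w\,\psi(\hat\gamma)$. The \emph{residual} of a pair $(\delta x,\delta s)\in\cN\times\cQ$ is
\[ r=C^{-1/2}\delta x+C^{1/2}\delta s-\xi . \]
A \emph{valid step} first multiplies each entry of $x$ and $s$ by a factor in $[e^{-\eta},e^\eta]$, which we call the \emph{drift}. It then adds a pair whose residual, in the state before the drift, satisfies $r=R_0r$ and $\|r\|_2\le\rho$.
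\end{definition}

\begin{definition}
Let $\Lambda=\alpha^{-2}$. Put $F=\Lambda\rho$ for the global norm, and $F=\Lambda^{K+3}\rho$ for the local norms. A state is \emph{centered} if, in every norm and for all $0\le i\le K$,
\[ \Psi_i:=\sum_{i'\ge i}\beta^{i-i'}\|\psi_{i'}(\gamma)\|^2\le B_i^2,\qquad\text{where }B_i=\Lambda^{i+1}F. \]
\end{definition}

In a centered state, $\|\psi(\gamma)\|\le2B_K=\Ot(\rho)$ in every norm. So $\|\psi_K(\gamma)\|_\infty=\Ot(\rho)<\eta\beta^K$, which implies
\begin{equation}\label{eq:close}
\|\gamma\|_\infty\le(K+1)/\beta,\qquad w=(1\pm O(1/\beta))\,g .
\end{equation}

\begin{lemma}\label{lm:step}
Take a valid step from a bounded, centered state. Let $h$, $z$, and $\ell$ be the changes of $\log w$, $\log c$, and $\log g$. In every norm of the old state, these vectors have size $\Ot(\rho)$, and
\[ \|h+\psi(\gamma)\|\le O(\alpha\log n)\|\psi(\gamma)\|+F,\qquad \|\ell\|\le(1-\alpha/2)\|h\|+F . \]
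\end{lemma}
\begin{proof}
Write $\simeq$ for equality up to a vector of norm $O(F/\Lambda)$. This covers errors $O(\rho)$ in the global norm and errors $O(\Lambda^{K+2}\rho)$ in a local norm. If $v=R_0v$, then $v_a^2\le\tau^0_a\|v\|_2^2$. Hence, in every norm,
\begin{equation}\label{eq:range}
\|v/\sqrt w\|=O(\|v\|_2)\qquad\text{whenever }v=R_0v.
\end{equation}
Put $y=\delta x/x$, $y'=\delta s/s$, and $\omega=(x/s)^{\alpha/2}=1\pm O(\alpha\log n)$. Divide the residual by $\sqrt w$. By~\eqref{eq:lip} and~\eqref{eq:range},
\begin{equation}\label{eq:newton}
\omega y+\omega^{-1}y'\simeq-\psi(\gamma).
\end{equation}

We claim that some $y''\simeq y'$ satisfies $\sum_aw_ay_ay''_a=0$, where the sum is over the coordinates that occur in the norm. If so, $\omega y$ and $\omega^{-1}y''$ are orthogonal in the same sense. Pythagoras and~\eqref{eq:close} then give
\begin{equation}\label{eq:pyth}
\|y\|,\|y'\|=O(\|\psi(\gamma)\|+F/\Lambda),\qquad \|y-y'\|\le\|y+y'\|+O(F/\Lambda).
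\end{equation}
For the global norm take $y''=y'$, since $\delta x^T\delta s=0$. Now~\eqref{eq:pyth} shows that $\|C^{1/2}\delta s\|_2=O(\Lambda^{K+2}\rho)$. For the local norm of $e$, note that $C^{1/2}\delta s$ is the sum of its images under $Q_0$ and $R_0$. By~\eqref{eq:range} we may drop the second image. What remains of $\delta s$ agrees on $e^+$ and $e^-$, whereas $\delta x_{e^+}=-\delta x_{e^-}$. This proves the claim.

So $y$ and $y'$ have size $\Ot(\rho)$ in every norm, and hence in $\ell_\infty$. The new state is therefore positive, and Taylor expansion gives
\[ h\simeq y+y',\qquad z\simeq(1-\alpha)(y-y'). \]
The first inequality now follows from~\eqref{eq:newton} and~\eqref{eq:pyth}. We also get $\|z\|\le(1-\alpha)\|h\|+O(F/\Lambda)$ and $\|z\|_g=O(\Lambda^{K+2}\rho)$.

Interpolate $\log c$ linearly. While $g$ is within a factor $2$ of its old value, Lemma~\ref{lm:sens} gives $\|\frac d{dt}\log g\|_\infty=\Ot(\rho)$. Thus $g$ stays within a factor $1\pm\Ot(\rho)$ throughout. Integrating Lemma~\ref{lm:sens} yields $\|\ell\|\le\sqrt{1-\alpha}\,\|h\|+O(F/\Lambda)$.
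\end{proof}

The relative error $O(\alpha\log n)$ in this lemma exceeds the margin $\alpha/2$. It does no harm, because only its square enters the next proof.

\begin{lemma}\label{lm:centered}
A valid step from a bounded, centered state leads to a centered state.
\end{lemma}
\begin{proof}
Fix $i$ and a norm $\|y\|^2=\sum_a\pi_ay_a^2$, with inner product $\langle\cdot,\cdot\rangle$. Let $U=\sum_{i'\ge i}\psi_{i'}$ and $\Phi=\sum_{i'\ge i}\beta^{i-i'}\psi_{i'}^2$. Then $\Psi_i=\sum_a\pi_a\Phi(\gamma_a)$. With $\lambda=2\eta\beta^{i+1}\le2\beta^{-2}$, we have $\Phi'=\lambda U$ and $\Phi(y)\le\lambda|y||U(y)|$.

The step replaces $\gamma$ by $\gamma'=\gamma+h-\ell$, and $\pi$ by some $\pi'$ with $\|\pi'/\pi-1\|=\Ot(\rho)$. The change of $\pi$ contributes at most
\[ \sum_a|\pi'_a-\pi_a|\Phi(\gamma'_a)\le\lambda\|\gamma'\|_\infty\|U(\gamma')\|\,\|\pi'/\pi-1\|=\lambda\,\Ot(\rho^2/\beta) \]
to $\Psi_i$. For the change of $\gamma$ we use the mean value theorem and~\eqref{eq:lip}. With $p=U(\gamma)$, the total increase of $\Psi_i$ is at most
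\begin{equation}\label{eq:incr}
\lambda\big(\langle p,h-\ell\rangle+\Ot(\rho^2/\beta)\big).
\end{equation}
This is always $\Ot(\rho^2/\beta^2)$, so we are done if $\Psi_i\le B_i^2/2$.

Otherwise $\|p\|^2\ge\Psi_i>B_i^2/2$, and therefore
\[ \|\psi(\gamma)-p\|+F\le\sum_{i'<i}B_{i'}+F=O(B_i/\Lambda)=O(\alpha^2)\|p\|. \]
Lemma~\ref{lm:step} gives $\|h+p\|=O(\alpha\log n)\|p\|$. Since $\langle p,h\rangle\le\frac12\|h+p\|^2-\|p\|\|h\|$, the second bound of that lemma gives
\[ \langle p,h-\ell\rangle\le O(\alpha^2\log^2n)\|p\|^2-\frac\alpha2\|p\|\|h\|\le-\frac\alpha3\|p\|^2\le-\rho^2 . \]
So~\eqref{eq:incr} is negative.
\end{proof}

\paragraph{Computing Leverage Scores}
Number the states $0,1,2,\dots$, and define states at real times by interpolating $\log x$ and $\log s$ linearly. The run is \emph{good up to $t$} if the states $0,\dots,t$ are bounded and centered and the steps between them are valid. In that case, Lemmas~\ref{lm:sens} and~\ref{lm:step} with~\eqref{eq:g} and~\eqref{eq:lip} show that on $[0,t]$ we have $w\le2g$ and
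\begin{equation}\label{eq:speed}
\|z\|_g,\ \|\dot w/w\|_g,\ \|\dot\gamma\|_g,\ \|\psi(\gamma)\|_g=\Ot(\rho),\qquad \|ZR_j\|_\Fr=\Ot(\rho\beta^{-j}),
\end{equation}
where again $z=\frac d{dt}\log c$.

For an integer time $t$, let $t_j$ be the largest multiple of $\beta^j$ that is at most $t$. Thus $t_L\le\dots\le t_0=t$. We perform level-$j$ solves only at multiples of $\beta^j$. As in~\cite{SS11}, we estimate $\tau^j$ by projecting random vectors. The vectors needed at time $t$ are prepared in advance and then corrected level by level.

\begin{algorithm}[ht]
\caption{\textsc{EstimateScores}$(j,t)$}\label{alg:scores}
\For{each of $\Theta(\beta^6\log n)$ fresh random vectors $\sigma\in\{\pm1\}^{2m}$}{
At time $t_j$, set $y=C^{-1/2}R_j\sigma$.\\
\For{$i=j-1,\dots,0$}{At time $t_i$, set $y=C^{-1/2}R_iC^{1/2}y$.}
}
At time $t$, \Return the average of the vectors $cy^2$.
\end{algorithm}

\begin{lemma}\label{lm:scores}
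Suppose the run is good up to $t$. Define $\hat g$ like $g$, with the outputs of Algorithm~\ref{alg:scores} in place of the $\tau^j$. With high probability, $\|\log(\hat g/g)\|_\infty\le\beta^{-3}$ at time $t$.
\end{lemma}
\begin{proof}
Fix $j$. Write $Y_i\sigma$ for the value of $y$ after level $i$. The columns of $Y_i$ lie in $\cN_j^\perp$, and those of $Y_i-Y_{i+1}$ lie in $\cQ_i$. Consider the time-dependent matrices
\[ A_i=R_iC^{1/2}Y_i=(I-Q_i)C^{1/2}Y_i . \]
We show by downward induction on $i$ that, throughout $[t_i,t]$ and for all $a$,
\begin{equation}\label{eq:rows}
\Big|\,\|A_i[a]\|_2-(\tau_a^j)^{1/2}\Big|\le\Ot(\beta\rho)\,\beta^{-j}\sqrt{g_a}.
\end{equation}

At time $t_j$ we have $A_j=R_j$. By Lemma~\ref{lm:deriv}(a) and~\eqref{eq:speed}, the length of any vector $A_j\sigma$ changes at relative rate $\Ot(\rho\beta^{-j})$. So on $[t_j,t]$ the matrix $A_j$ keeps its rank, and its nonzero singular values are $1\pm\Ot(\rho)$. Its range is that of $R_j$. Hence $A_jA_j^T$ lies between $(1\pm\Ot(\rho))R_j$ in the semidefinite order. This gives~\eqref{eq:rows} for $i=j$.

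Let $i<j$ and $\Delta=A_i-A_{i+1}$. Then $\Delta=R_i\Delta$. We also have $A_i=R_iC^{1/2}Y_{i+1}$. At time $t_{i+1}$ the columns of $C^{1/2}Y_{i+1}$ lie in the range of $R_{i+1}$, so $\Delta=0$ at that time. By induction, $\|A_{i+1}[a]\|_2=O(\beta^{-j}\sqrt{g_a})$ on $[t_{i+1},t]$. Lemma~\ref{lm:deriv}(a) now gives
\[ \|\dot\Delta\|_\Fr\le\|ZA_{i+1}\|_\Fr+\|ZR_i\|_\Fr\|\Delta\|_\Fr\le\Ot(\rho\beta^{-j})+\Ot(\rho\beta^{-i})\|\Delta\|_\Fr . \]
The interval has length at most $\beta^{i+1}$, so $\|\Delta\|_\Fr=\Ot(\rho\beta^{i+1-j})$ by Gr\"onwall's inequality. Therefore
\[ \|\Delta[a]\|_2\le(\tau^i_a)^{1/2}\|\Delta\|_\Fr=\Ot(\beta\rho)\,\beta^{-j}\sqrt{g_a}, \]
which proves~\eqref{eq:rows}.

At time $t$, it follows that $\beta^{2j}\|A_0[a]\|_2^2$ and $\beta^{2j}\tau^j_a$ differ by $\Ot(\beta^{-4})g_a$. The algorithm averages the squares of $(A_0\sigma)_a$. The vectors $\sigma$ reserved for time $t$ affect none of the states $0,\dots,t$, so they are independent of $A_0$. By the Johnson--Lindenstrauss lemma for random signs~\cite{Ach03}, the averages are within a factor $1\pm\beta^{-3}/4$ of $\|A_0[a]\|_2^2$ with high probability. Summing over $j$ finishes the proof.
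\end{proof}

\paragraph{Computing the Newton Step}
At each integer time we put $\hat\gamma=\log(w/\hat g)$, which determines $\xi$ as in Definition~\ref{def:step}. The pair $(\delta x,\delta s)$ is again obtained by correcting an old solution.

\begin{algorithm}[ht]
\caption{\textsc{NewtonStep}$(t)$}\label{alg:newton}
At time $t_L$, find $(\delta x,\delta s)$ with residual $0$ by one Laplacian solve on $G$.\\
\For{$j=L-1,\dots,0$}{
At time $t_j$, let $r$ be the current residual of $(\delta x,\delta s)$.\\
Set $\delta x=\delta x-C^{1/2}N_jr$ and $\delta s=\delta s-C^{-1/2}Q_jr$.
}
\Return $(\delta x,\delta s)$.
\end{algorithm}

The work at level $j$ depends on $t$ only through $t_j$, so it is done once per $\beta^j$ steps.

\begin{lemma}\label{lm:newton}
Suppose the run is good up to $t$, and all estimates so far satisfy $\|\hat\gamma-\gamma\|_\infty\le\beta^{-3}$. Then the output of Algorithm~\ref{alg:newton} has, at time $t$, a residual with $r=R_0r$ and $\|r\|_2\le\rho$.
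\end{lemma}
\begin{proof}
Level $j$ replaces the residual $r$ by $R_jr$. This gives the first property. We show by downward induction that the residual after level $j$ has length $\Ot(\rho/\beta)$ at time $t_j$. For $j=L$ it is zero.

Let $(\delta x,\delta s)$ be the pair after level $j+1$. Put $\xi^\circ=-\sqrt w\,\psi(\gamma)$. By~\eqref{eq:lip}, $\|\xi-\xi^\circ\|_2=\Ot(\rho/\beta)$ at integer times. It therefore suffices to show that each of the vectors
\[ R_jC^{-1/2}\delta x,\qquad R_jC^{1/2}\delta s,\qquad R_j\xi^\circ \]
moves by $\Ot(\rho/\beta)$ during $[t_{j+1},t_j]$, an interval of length at most $\beta^{j+1}$.

The vectors $C^{-1/2}\delta x$ and $C^{1/2}\delta s$ are orthogonal. At time $t_{j+1}$ their sum has length $\Ot(\rho)$, so each of them does. The matrix $R_j$ acts on the first as $I-N_j$ and on the second as $I-Q_j$. By Lemma~\ref{lm:deriv}(a) and~\eqref{eq:speed}, both images move at relative speed $\Ot(\rho\beta^{-j})$. So they move by $\Ot(\beta\rho^2)$ in total.

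For the third vector, Lemma~\ref{lm:deriv}(b) gives $\|\dot R_j\xi^\circ\|_2=\Ot(\rho^2\beta^{-j})$. The bound on $\psi'$, Cauchy--Schwarz, and~\eqref{eq:speed} give
\[ \|R_j\dot\xi^\circ\|_2\le\sum_a(\tau^j_a)^{1/2}|\dot\xi^\circ_a|
\le O(\beta^{2-j})\sum_ag_a\big(|\psi(\gamma_a)|+\eta\big)\Big(\frac{|\dot w_a|}{w_a}+|\dot\gamma_a|\Big)=\Ot(\beta^{2-j}\rho^2). \]
So it moves by $\Ot(\beta^3\rho^2)=\Ot(\rho/\beta^2)$.
\end{proof}

\paragraph{Algorithm}
We start with all conductances equal to $1$. A first stage moves $x$ to the feasible point $\xm$, and a second stage increases the cost scale $\theta$. Let $J=\Theta(\eta^{-1}\log n)$ be a sufficiently large multiple of $\beta^L$; it exists since $\beta^L\le1/\eta$. Let $\theta_0=1/\poly(n)$ be sufficiently small. Call a vector \emph{symmetric} if it lies in $\cQ_0$.

\begin{algorithm}[ht]
\caption{\textsc{MinCostCirculation}}\label{alg:main}
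Build the hierarchy and compute a symmetric estimate $\hat g$ of $g(\mathbf 1)$.\\
Set $x=s=\sqrt{\hat g}$, $d=\log(\xm/x)/J$, and $\theta=0$.\\
\For{$J$ steps}{
Compute $\xi$ from a symmetric estimate $\hat g$.\\
Set $(x,s)=(e^dx,\ s+C^{-1/2}\xi)$.
}
\While{$\theta<n^2$}{
Compute $\xi$, and then $(\delta x,\delta s)$ by \textsc{NewtonStep}.\\
\lIf{$\theta=0$}{set $(s,\theta)=(s+\theta_0q,\ \theta_0)$}
\lElse{set $(s,\theta)=(e^\eta s,\ e^\eta\theta)$}
Set $(x,s)=(x+\delta x,\ s+\delta s)$.
}
\Return $x$, rounded to the nearest integers.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:circ}]
We first assume exact arithmetic, and show by induction that the run of Algorithm~\ref{alg:main} is good. The first estimate is computed directly, as in Algorithm~\ref{alg:scores} with $t=0$. So the first state has $\|\gamma\|_\infty\le\beta^{-3}$ and is centered. By Lemma~\ref{lm:centered}, it remains to check that the steps are valid and the states bounded. By~\eqref{eq:g} and~\eqref{eq:close}, the entries of $w$ lie between $n/(2m)$ and $\Ot(n)$ in every centered state.

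In the first stage $x$, $s$, and $c$ are symmetric. Since $R_j$ annihilates $C^{1/2}\cQ_0$, the vectors $\tau^j$ and $g$ are symmetric too. We may thus use the estimate for $e^+$ on both halves. Then $\delta s=C^{-1/2}\xi$ lies in $\cQ_0$, and $(0,\delta s)$ has residual $0$. Also $\|d\|_\infty\le\eta$, so the steps are valid. Each entry of $x$ stays between its first value and its value in $\xm$, so the states are bounded.

In the second stage $x\in\xm+\cN$ and $s\in\theta q+\cQ$. The steps are valid by Lemmas~\ref{lm:scores} and~\ref{lm:newton} and the choice of $\theta_0$. We have $x\le2\xm$ and
\[ s^T\xm=s^Tx+\theta q^T(\xm-x)\le\poly(n). \]
This bounds $x$ and $s$ from above, and $xs=w$ then bounds them from below.

At the end, \eqref{eq:gap} gives $q^T(x-x^*)\le\Ot(n)/n^2$. By Lemma~\ref{lm:prep}, rounding yields the optimum.

\emph{Precision.} In bounded states all our projections are $\poly(n)$-Lipschitz in $c$. Each vector we compute comes from the states through a chain of $O(k)$ solves. Hence, for any constant $C_0$, words of $O(\log n)$ bits and polynomially accurate solves give $\hat\gamma$, $\delta x$, and $\delta s$ up to error $n^{-C_0}$. For the analysis, project each computed $\delta x$ and $\delta s$ onto $\cN$ and $\cQ$, and apply the drifts exactly. There are polynomially many steps, and the drifts multiply to $\poly(n)$. So the resulting states differ from the stored ones by $n^{O(1)-C_0}$. They satisfy the affine constraints exactly, and all other estimates above gain an additive term of that size. This is negligible for large $C_0$.

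\emph{Rounds.} The parameters are made known to all nodes in $O(D)$ rounds, after which the schedule is fixed. There are $\Ot(1/\eta)=\sqrt n\,\beta^{O(1)}$ steps. Apart from the solves, all operations concern single arcs. At a multiple of $\beta^j$ we perform one level-$j$ projection for Algorithm~\ref{alg:newton}. We also perform $\Ot(\beta^6)$ of them for each of the next $\beta^j$ steps of Algorithm~\ref{alg:scores}, and these form one batch. By Lemma~\ref{lm:hierarchy} this takes $\beta^{2j+O(1)}$ rounds. At a multiple of $\beta^L$ we spend $O(T)$ rounds more. Together with the construction of the hierarchy, the total is
\[ \sqrt n\,\beta^{O(1)}\Big(\beta^L+\sum_{j<L}\frac{\beta^{2j}}{\beta^j}+\frac T{\beta^L}\Big)=\sqrt{nT}\,\beta^{O(1)}.\qedhere \]
\end{proof}

\section{Building the Hierarchy}\label{sc:hierarchy}

This section proves Lemma~\ref{lm:hierarchy}. Put $b=\beta^2$. A graph has \emph{conductance} at least $\varphi$ if every cut contains at least $\varphi$ times as many edges as the smaller of the degree sums of its two sides. We use the following results.

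\begin{enumerate}[(T1)]
\item In $\poly(1/\epsilon,\log n)$ rounds, one can remove at most an $\epsilon$ fraction of the edges so that all components have conductance $1/\poly(1/\epsilon,\log n)$~\cite{CS20}.
\item In a network of conductance $\varphi$, each of the following takes $\poly(1/\varphi)n^{o(1)}$ rounds: routing, if each node sends and receives $O(1)$ words~\cite{GKS17,CS20}; and simulating one step of a PRAM with one processor per node~\cite{GL18}.
\item On a graph with $p$ edges, a PRAM can remove $\Ot(\varphi p)$ edges so that all components have conductance at least $\varphi$, with work $\Ot(p/\varphi^2)$ and depth $\Ot(1/\varphi^4)$~\cite{CMPS25}. Parallel edges and loops are handled by subdividing edges and turning loops into pendant edges. A loop adds $1$ to the degree.
\item On a graph with $p$ edges and polynomially bounded integer data, a PRAM finds an integral minimum cost maximum flow with work $\Ot(p^{3/2})$ and depth $\Ot(\sqrt p)$~\cite{LS14,BGJV25}. A minimum cut follows within the same bounds by a reachability computation~\cite{UY91}.
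\item In the cut-matching game, one player repeatedly bisects a set, and the other answers with a perfect matching between the two sides. The first player can ensure that after $\Ot(1)$ turns the union of the matchings has edge expansion $\Omega(1)$~\cite{KRV09}. Each of her moves averages a random vector along the earlier matchings and sorts the result.
\item A Laplacian system on a network can be solved to error $1/\poly(n)$ with $n^{o(1)}$ ordinary rounds and $n^{o(1)}$ \emph{part-wise aggregations}~\cite{FGL21,ALH22}. In such an aggregation, each node lies in $n^{o(1)}$ connected parts, knows their identifiers, and has a value for each. It must learn an aggregate, such as the sum or minimum, of the values in each of its parts.
\end{enumerate}

A connected instance of size below $\beta$ is gathered and solved at one node, at a cost of $\beta^{O(1)}$ steps. Thus all failure probabilities are polynomially small in $n$.

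We first describe how to merge clusters on a PRAM. For a vertex set $S$ of a multigraph and $v\in S$, let $\out_S(v)$ be the number of edges at $v$ that leave $S$. Functions on vertices extend to sets by summation.

\begin{lemma}\label{lm:linked}
Let $Y_0$ be a vertex set with $p$ incident edges in a connected multigraph $H$. A PRAM with $p$ processors can do the following in $\sqrt p\,b^{O(1)}$ steps.
\begin{enumerate}[(a)]
\item Partition $Y_0$ so that $O(p/b+\out_{Y_0}(Y_0))$ edges run between different parts.
\item Given at most $\out_S(v)$ terminals at each vertex $v$ of each part $S$, build a graph on the terminals of each part with maximum degree $\Ot(1)$ and conductance $1/\Ot(1)$. Embed the edges of these graphs as paths of length $\Ot(b)$ in $H[Y_0]$, with each edge of $H$ on $\Ot(1)$ paths.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Start with $Y=Y_0$. Add $b\out_Y(v)$ loops at each vertex $v$ of $H[Y]$, and let $\mu$ be the resulting degrees. Apply (T3) with $\varphi=1/\Ot(b)$. Let $d(v)$ be the number of edges and loops removed at $v$, and choose $\varphi$ so that $d(Y)\le\mu(Y)/(4b)$. Let $\nu=\mu-d$, and let $e(\cdot,\cdot)$ count the remaining edges between two sets.

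In each component $P$, use a minimum cut to split $P$ into sets $S$ and $Z$ that minimize
\[ \nu(Z)/b+e(Z,S)+d(S). \]
Output $S$ as a part, and repeat with the union of the sets $Z$ as the new $Y$.

Comparing with $Z=\emptyset$ gives $\nu(Z)/b+e(Z,S)\le d(Z)$. So the next value of $\mu(Y)$ is at most
\[ \sum_P\big(\nu(Z)+b\,e(Z,S)+b\,d(Z)\big)\le2b\,d(Y)\le\mu(Y)/2 . \]
There are thus $O(\log n)$ iterations. Each separates the ends of at most $2d(Y)\le\mu(Y)/b$ edges, which proves (a).

(b) Consider a part $S$ and its component $P$. Moving a set $X\subseteq S$ into $Z$ does not decrease the objective, so $e(X,Z)+d(X)\le e(X,S\setminus X)+\nu(X)/b$. The loops that remain at $X$ account for at most $\nu(X)/b$ edges leaving $Y$. Hence
\[ \out_S(X)\le e(X,Z)+d(X)+\nu(X)/b\le e(X,S\setminus X)+2\nu(X)/b . \]
Put $\kappa=\lceil1+2/(b\varphi)\rceil=\Ot(1)$. By the conductance of $P$, every $X\subseteq P$ with $\nu(X)\le\nu(P)/2$ satisfies $\out_S(X\cap S)\le\kappa\,e(X,P\setminus X)$.

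Play the game (T5) on two copies of each terminal. Let $A$ and $B$ be disjoint sets of copies of equal size, and let $A(X)$ and $B(X)$ count those in $X$. Applying the last bound to $X$ or its complement gives
\begin{equation}\label{eq:cut}
|A(X)-B(X)|\le2\kappa\,e(X,P\setminus X)\qquad\text{for all }X\subseteq P.
\end{equation}

Give the edges of $P$ capacity $8\kappa$, and consider an integral flow that matches only some of $A$ to $B$. Let $X$ contain all unmatched copies of $A$ and no unmatched copy of $B$. The net flow out of $X$ is at most $A(X)-B(X)$. By~\eqref{eq:cut}, at most $5/8$ of the edges leaving $X$ are saturated outwards. So one step of a breadth-first search in the residual graph increases $\nu(X)$ by at least $\frac38\varphi\min\{\nu(X),\nu(P\setminus X)\}$. There is therefore an augmenting path of length $O(\varphi^{-1}\log n)=\Ot(b)$.

Consequently $A$ can be matched to $B$ by paths of average length $\Ot(b)$. We find such a flow by (T4) with unit costs, and split it into paths by list ranking. Keep the shorter half of the paths, and repeat on the other copies. After $O(\log n)$ repetitions we have a perfect matching with congestion $\Ot(1)$ and path lengths $\Ot(b)$.

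At the end of the game, identify the two copies of each terminal. The components $P$ of one iteration of (a) are disjoint, so the total congestion is $\Ot(1)$. All instances have total size $\Ot(bp)$, so (T3) and (T4) give the time bound.
\end{proof}

We keep the ports of each cluster numbered consecutively. In an \emph{exchange} at level $j$, every port sends and receives at most one word within its own cluster, addressed by number.

\begin{lemma}\label{lm:exchange}
In $\sqrt n\,b^{L/2+O(1)}$ rounds we can compute a hierarchy with these properties.
\begin{enumerate}[(a)]
\item Level $j$ has $\Ot(n/b^j)$ ports, and each node belongs to $O(\log n)$ of its clusters.
\item A batch of $b^j$ exchanges at level $j$ takes $b^jn^{o(1)}$ rounds.
\item Each cluster of level $j+1$ has a PRAM with a processor at each of its level-$j$ ports. One step of all these PRAMs takes $b^{O(1)}$ exchanges at level $j$.
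\end{enumerate}
\end{lemma}
\begin{proof}
For level $0$, apply (T1) with $\epsilon=1/2$, make the components clusters, and repeat on the removed links. This ends after $O(\log n)$ repetitions. The clusters share no links, so (T2) gives (b).

Suppose level $j$ is built and has $n_j$ ports. If it has only one cluster, we keep that cluster on all later levels. Otherwise let $H$ be the multigraph on its clusters, with one edge for each pair of ports at the same node. It has $\Ot(n_j)$ edges. Let $\Gamma$ be the graph on the ports that has these edges, and in addition a fixed constant-degree expander on the ports of each cluster. A round of $\Gamma$ takes $O(1)$ exchanges.

\emph{Forming groups.} Apply (T1) to $\Gamma$ with $\epsilon=1/b$. For each component, the clusters with more than half of their ports in it form a \emph{group}. Each other cluster is a group by itself. Call a port \emph{stray} if its component contains at most half of the ports of its cluster. By the expansion inside clusters, there are $\Ot(n_j/b)$ stray ports. An edge of $H$ between two groups was removed or has a stray end. So there are $\Ot(n_j/b)$ such edges.

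By (T2), each group simulates a PRAM on its component, or on its own expander if it has no component. Stray ports are paired with other ports of their cluster, which act for them. A step takes $b^{O(1)}$ exchanges. The new clusters will lie inside groups, so this gives (c).

\emph{Forming clusters.} Apply Lemma~\ref{lm:linked}(a) to each group, and merge each part into a cluster of level $j+1$. In total, $\Ot(n_j/b)$ edges of $H$ run between different parts. For each new port $(v,S)$, choose an edge of $H$ that arises at the node $v$ and leaves $S$. Its end in $S$ is an old port, which hosts the new one. Different new ports get different edge ends. This proves (a), and shows that the new ports are admissible terminals for Lemma~\ref{lm:linked}(b). Applying both parts of that lemma costs $\sqrt{n_j}\,b^{O(1)}$ exchanges, or $\sqrt n\,b^{j/2+O(1)}$ rounds.

\emph{Exchanges.} By (T2), an exchange at level $j+1$ takes $n^{o(1)}$ rounds of the embedded graphs. We run $b^{j+1}$ exchanges side by side. So in each such round we must send $b^{j+1}$ words along each embedded path. Crossing an edge of $H$ happens inside a node and is free. Crossing a vertex of $H$ is a hop between two ports of a level-$j$ cluster. Each path has $\Ot(b)$ hops, and each port takes part in $\Ot(1)$ hops.

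Cut each message into $b$ packets of $b^j$ words, and send them one after another. This takes $\Ot(b)$ phases, in each of which a hop carries at most one packet per direction. A phase is a batch of $\Ot(b^j)$ exchanges at level $j$. The total is $b^{j+1}n^{o(1)}$ rounds. As there are $O(k)$ levels, the factors $n^{o(1)}$ multiply to $n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:hierarchy}]
Take the hierarchy of Lemma~\ref{lm:exchange}. To fix the potentials of the ports to zero, glue two copies of the cluster along its ports, give them opposite right-hand sides, and take the antisymmetric part of the solution. Connected sets of this graph project to connected sets of the cluster. We apply (T6) to each connected component. An ordinary round of $b^j$ instances takes $O(b^j)$ rounds. It remains to perform $b^j$ part-wise aggregations in $b^{j+O(1)}$ rounds.

Let $P$ be a part in a level-$j$ cluster $S$. A port $(v,S')$ of any level with $v\in P$ and $S'\subseteq S$ is a \emph{port of $P$}. Each node places its value at one of its level-$0$ ports of $P$. For $i=0,\dots,j$, each level-$i$ cluster combines the values that it holds for $P$. If $i<j$ and the cluster has a level-$i$ port of $P$, it passes the result to one such port. Otherwise the cluster has received all values of $P$, because $P$ is connected, and the result is final. Running the stages backwards delivers it to all nodes of $P$.

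Each stage sorts $n^{o(1)}$ items per port by part identifier and combines them. This takes $n^{o(1)}$ PRAM steps. Stage $0$ uses (T2) on the cluster itself. Stage $i\ge1$ involves only ports of level $i-1$, and uses Lemma~\ref{lm:exchange}(c). By Lemma~\ref{lm:exchange}(b), $b^j$ instances take $b^{j+O(1)}$ rounds together.
\end{proof}

\appendix
\section{Minimum Cost Flow}\label{app:flow}

The reductions in this appendix are standard. The random perturbation follows Daitch and Spielman~\cite{DS08}, and the bit scaling follows Gabow~\cite{Gab85}.

\begin{lemma}\label{lm:prep}
In Theorem~\ref{thm:circ} we may assume that every link carries an arc, that $u/2$ is a circulation, and that there is an integral optimum $f^*$ with $\|f-f^*\|_\infty\le q^T(f-f^*)$ for every feasible circulation $f$.
\end{lemma}
\begin{proof}
Let $M$ bound the absolute values of the data. Delete arcs of capacity $0$. Put an arc of capacity $1$ on every empty link, and then give every arc a reversed twin of the same capacity. All new arcs cost $nM+1$. Every simple cycle through one has positive cost, so no optimum uses them.

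Next, replace $q$ by $(mMR+1)q+r$, where the $r_e$ are independent and uniform in $\{1,\dots,R\}$ and $R=\poly(n)$ is large. An integral optimum for the new costs is optimal for the old ones. As a function of one $r_e$, the optimal cost is concave and piecewise linear, with integer slopes in $[0,M]$. It has at most $M$ breakpoints, and only there can two optima differ on $e$. So the optimum $f^*$ is unique with probability at least $1-mM/R$. In that case, $f-f^*$ is a nonnegative combination of residual cycles of $f^*$, each of cost at least $1$. This gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We use three nested loops, each with $O(\log(nM))$ iterations.

\emph{Flow value.} We find the maximum value by binary search. To test a value $F$, add arcs of capacity $F$ and cost $nM+1$ along an $s$-$t$ path of the network, and send $F$ units over them. A minimum cost circulation in the residual graph gives a cheapest flow of value $F$. It avoids the new arcs exactly when $F$ is feasible. Indeed, a simple cycle has negative cost if it lowers the flow on a new arc and raises it on none.

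\emph{Capacities.} Let $f$ be an integral optimal circulation for the capacities $\lfloor u/2\rfloor$. Among the integral optima for $u$, let $f^*$ be closest to $2f$ in $\ell_1$. Decompose $f^*-2f$ into unit cycles without cancellation. Each has negative cost. Since $2f$ is optimal for $2\lfloor u/2\rfloor$, each must use an arc whose only residual capacity is the one extra unit. So there are at most $m$ cycles. It thus suffices to solve the residual problem of $2f$ with its capacities capped at $m$.

\emph{Costs.} Suppose we have an optimum for the costs $q/2$, rounded towards zero, and integer potentials that make all residual reduced costs nonnegative. Double the potentials. Under $q$, the residual reduced costs are now at least $-1$. Cap them at $n$, and solve the residual problem by Theorem~\ref{thm:circ}. Its optimum uses no capped arc, since every simple cycle through one has positive cost.

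To update the potentials, compute distances from one node in the residual graph of this optimum. We first add arcs of cost $n^2$ in both directions on all links, which makes all nodes reachable and creates no negative cycle. The distances remain valid potentials when the caps are lifted. Shortest paths with polynomially bounded integer weights of either sign take $n^{o(1)}(n^{2/5}D^{2/5}+\sqrt n+D)\le n^{o(1)}\sqrt{nD}$ rounds~\cite{ABC24}.

In total we make $O(\log^3(nM))$ calls to Theorem~\ref{thm:circ} and to the shortest path algorithm. As $D\le\TL$, the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We have $\TL=n^{o(1)}(\sqrt n+D)$ in general~\cite{FGL21}, and $\TL=n^{o(1)}D$ for excluded-minor networks~\cite{ALH22}. This gives the bounds for flows.

For matching, let each node $v$ also simulate a copy $v'$. Join the copies of neighbors in both directions by arcs of cost $0$ and capacity $n$. Add a unit arc of cost $0$ from $v'$ to $v$ for each left node, and from $v$ to $v'$ for each right node. Direct each original edge from left to right, with capacity $1$ and its negated weight as cost. An integral minimum cost circulation gives a maximum weight matching. The new network has $2n$ nodes and diameter at most $D+1$, so Theorem~\ref{thm:circ} applies.
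\end{proof}

\end{document}
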